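# A flat compactification

Claude

*Autonomous unpublished manuscript*

**Résumé.** Tout morphisme plat et de présentation finie entre schémas affines est le composé d'une immersion ouverte et d'un morphisme projectif et plat. Aucune hypothèse n'est faite sur la base, et on ne l'éclate pas. En particulier, le théorème principal de Zariski admet une forme plate.

**Abstract.** Let $T\to S$ be a flat morphism of finite presentation between affine schemes, with fibres of dimension at most $n$. We prove that $T$ is an open subscheme of a flat projective $S$-scheme which is finite over $\mathbf P^n_S$. There is no hypothesis on the ring of $S$, and $S$ is not blown up. If the fibres of $T$ are Cohen–Macaulay of pure dimension $n$, the compactification can be taken finite locally free over $\mathbf P^n_S$. For $n=0$ this is a flat form of Zariski's Main Theorem. We deduce a description of all flat algebras of finite presentation by equations, and a description of the separated étale schemes over an excellent regular affine base.

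**Contents.** Introduction. 1. Preliminaries. 2. Known cases. 3. Approximation by standard modules. 4. An algebra with small multiplication. 5. Existence of the compactification. 6. Consequences. 7. Examples.

## Introduction

Let $S$ be an affine scheme and $T\to S$ a separated, flat morphism of finite presentation. By Nagata's theorem, $T$ is open in a proper $S$-scheme. If $T$ is quasi-finite, Zariski's Main Theorem makes it open in a finite one. Neither construction preserves flatness.

This difficulty is visible in Ferrand's article [Fe], which attaches a separated étale scheme $\pi^s(T/S)$ to each flat $S$-scheme of finite presentation, when $S$ has finitely many irreducible components. If $T$ is proper and smooth, $\pi^s(T/S)$ is the Stein factorization, and is finite flat. In general it is only quasi-finite. One is led to ask whether $T$ and $\pi^s(T/S)$ can be completed without leaving the category of flat $S$-schemes. We show that every affine object of this category can be so completed.

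**Theorem.** *Let $T\to S$ be a flat morphism of finite presentation between affine schemes, with fibres of dimension $\le n$. Then $T$ is an open subscheme of a flat projective $S$-scheme $\overline T$ of finite presentation, finite over $\mathbf P^n_S$. If the fibres of $T$ are Cohen–Macaulay of pure dimension $n$, one can take $\overline T$ finite locally free over $\mathbf P^n_S$.*

Flat compactifications were known to exist in three situations:

1) over a Dedekind base;

2) after blowing up the base, by Raynaud and Gruson;

3) locally on $T$, for morphisms with explicit equations, such as étale or smooth morphisms.

To our knowledge the theorem is new already for étale morphisms of affine schemes. The lack of such a statement is a familiar obstacle in duality theory. For instance, Sastry [Sa, 1.1] has to study Cohen–Macaulay morphisms through local compactifications which are only equidimensional. Macaulayfication [Če] provides compactifications with Cohen–Macaulay total space, but these need not be flat over $S$.

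The usual way of improving a compactification is to dominate it by another, and this cannot work here. In characteristic zero, a normal domain which is finite and not flat over a regular subring has no finite extension flat over that subring, because of the trace. We go in the opposite direction: we pinch the boundary and attach new components along it.

Here is the construction for a quasi-finite flat algebra $B$ over a noetherian ring $A$. Let $R\subset B$ be a finite subalgebra given by Zariski's theorem. By Lazard's theorem, the inclusion factors as
$$R\xrightarrow{\ \iota\ }F\xrightarrow{\ \varphi\ }B,$$
where $F$ is a finite free $A$-module. One would like to multiply in $F$ by the rule $x*x'=\iota(\varphi(x)\varphi(x'))$. This is not defined, since $\varphi(x)\varphi(x')$ has poles along the boundary.

We therefore tensor with a finite free non-unital $R$-algebra whose structure constants vanish to high order along the boundary, and which acquires a factor $B$ over $\operatorname{Spec}B$. If the boundary is a principal divisor, such an algebra exists in rank one. Its existence for an arbitrary affine open subscheme is the main point of the article (4.1.1).

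In positive relative dimension, $B$ need not be flat over any polynomial ring over which it is quasi-finite. We then choose coordinates adapted to the depth of the fibres, and replace free modules by successive extensions of polynomial rings in fewer variables (3.1.1).

The construction yields equations. *An algebra is flat and of finite presentation if and only if its spectrum is open in the spectrum of an algebra defined by a finite monic Gröbner basis* (6.2.1). This is an analogue, for all flat morphisms, of the standard presentation of étale morphisms. It also follows that, over an excellent regular affine base, every $\pi^s(T/S)$ is open in a finite free $S$-scheme (6.3.1).

Two features of the theorem cannot be removed, even for étale morphisms (§7): $T$ is assumed affine, and $T$ need not be dense in $\overline T$. We do not know whether density can be achieved in pure relative dimension $n\ge1$. Nor do we know whether the theorem extends to affine morphisms over a projective base.

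Several ingredients are borrowed. Lemma 1.3.1 uses Nagata's device of rapidly increasing exponents. Standard modules are a form of Stanley decomposition, and are close to the dévissages of [RG]. The duality argument of §3 is that of Angeleri Hügel and Trlifaj [AT]. The complex used in §4 belongs to the Eagon–Northcott family [Ei, A2.6], and we obtain it by Kempf's method of pushing forward a Koszul complex.

## 1. Preliminaries

### 1.1. Definitions

Algebras are commutative and associative. They have a unit unless they are called *non-unital*. We write $S=\operatorname{Spec}A$, and $\operatorname{fd}$ for flat dimension.

**1.1.1.** A *flat compactification* of an $S$-scheme $T$ is an open immersion of $T$ into a proper flat $S$-scheme of finite presentation. Density is not required. Conditions on the dimension of fibres apply to the non-empty fibres.

**1.1.2.** Fix $n\ge 0$, and put
$$\Lambda=A[y_1,\dots,y_n],\qquad \Lambda_d=\Lambda/(y_{d+1},\dots,y_n)\quad(0\le d\le n).$$
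A $\Lambda$-module is *standard* if it has a finite filtration each of whose quotients is isomorphic to some $\Lambda_d$. A $\Lambda$-algebra is *standard* if it has the form $\Lambda\oplus F$, where $F$ is an ideal and a standard module. Standard modules are free over $A$, and both notions are stable under any base change $A\to A'$.

**1.1.3.** *(Denominators.)* Let $R\subset B$ be noetherian rings such that $\operatorname{Spec}B\to\operatorname{Spec}R$ is an open immersion. Call an ideal $I\subset R$ *admissible* if $IB=B$. A finite intersection of admissible ideals is admissible.

For a finite subset $\Sigma\subset B$, the ideal $\{a\in R\mid a\Sigma\subset R\}$ is admissible, because $R_{\mathfrak p}=B_{\mathfrak p}$ at each point $\mathfrak p$ of the open subscheme. Likewise, let $M$ be a $B$-module generated by an $R$-submodule $M_0$. Then any finite subset of $M$ is carried into $M_0$ by an admissible ideal.

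### 1.2. Results used

**1.2.1.** *Zariski's Main Theorem* [EGA IV, 8.12.6]. A quasi-finite algebra $B$ over a noetherian ring contains a finite subalgebra $R$ such that $\operatorname{Spec}B\to\operatorname{Spec}R$ is an open immersion.

**1.2.2.** *Lazard's theorem* [La, I, 1.2]. A homomorphism from a finitely presented module to a flat module factors through a finite free module.

**1.2.3.** Let $R$ be noetherian, and let $L=(L_N\to\cdots\to L_0)$ be a complex of finite free $R[u_1,\dots,u_N]$-modules. Suppose that $L\otimes_R\kappa$ has homology of finite length for every residue field $\kappa$ of $R$. Then $H_0(L)$ is flat over $R$.

Indeed, $L\otimes_R\kappa$ is exact in positive degrees by the acyclicity lemma of Peskine and Szpiro [Ei, 20.11]. One then applies the fibre criterion [Ma, 22.5] to the differentials in turn, starting from $L_N$.

### 1.3. Three lemmas

**1.3.1 Lemma.** *Let $A$ be noetherian and $T=\operatorname{Spec}B$ of finite type over $S$. Let $W_0\subset\cdots\subset W_n=T$ be closed subsets such that the fibres of $W_d\to S$ have dimension $\le d$. Then there are $y_1,\dots,y_n\in B$ such that $y_d$ vanishes on $W_{d-1}$ and the morphism $(y_1,\dots,y_n):T\to\mathbf A^n_S$ is quasi-finite.*

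*Proof.* We use induction on $n$, for all $A$ at once. There is nothing to prove for $n=0$. Choose generators $b_1,\dots,b_m$ of the algebra $B$, and generators $a_1,\dots,a_r$ of an ideal defining $W_0$. Let $z_1,z_2,\dots$ be the finite list consisting of the $a_i$ and the $a_ib_j$.

Let $V$ be an irreducible component of positive dimension of a geometric fibre of some $W_d$. By Bézout's inequality [Fu, 12.3.1], the degree of $V$ in $\mathbf A^m$ is bounded independently of $V$ and of the fibre. Cutting by general hyperplanes, we find an irreducible curve $D\subset V$ satisfying the same bound. Hence there is an integer $c$, independent of all these choices, which bounds the orders of the poles of the $z_i$ on the smooth complete model of $D$. Put
$$y_1=\sum_i z_i^{(c+1)^i}.$$

This function vanishes on $W_0$. The curve $D$ is not contained in a fibre of $W_0$, so some $a_i$ is non-zero on $D$. Some $b_j$ is non-constant on $D$. One of $a_i$ and $a_ib_j$ is therefore non-constant, and has a pole at some place. At that place, let $z_k$ be the last member of the list having a pole. Its term in $y_1$ has a pole of order at least $(c+1)^k$, whereas the other terms have poles of order at most $c(c+1)^{k-1}$. Thus $y_1$ is non-constant on $V$.

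It follows that, for $d\ge1$, the fibres of $y_1:W_d\to\mathbf A^1_S$ have dimension $\le d-1$. Apply the induction hypothesis to the chain $W_1\subset\cdots\subset W_n$ over $\mathbf A^1_S$. ∎

**1.3.2 Lemma.** *Let $A$ be noetherian, and let $T=\operatorname{Spec}B$ be of finite type over $S$, with fibres of dimension $\le n$. Let $M$ be a finite $B$-module, flat over $A$, with support $T$. Then $B$ can be made a quasi-finite $\Lambda$-algebra in such a way that*
$$\operatorname{fd}_\Lambda M\le n,\qquad \operatorname{fd}_\Lambda M[1/y_d]\le n-d\quad(1\le d\le n).\tag{$*$}$$
*If $B$ is flat over $A$ with Cohen–Macaulay fibres of pure dimension $n$, it is flat over $\Lambda$ for every quasi-finite $\Lambda$-algebra structure.*

*Proof.* For $t\in T$ above $s\in S$, put
$$\delta(t)=\operatorname{depth}\bigl(M_t\otimes\kappa(s)\bigr)+\operatorname{trdeg}\bigl(\kappa(t)/\kappa(s)\bigr).$$
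Then $0\le\delta(t)\le n$. Let $T\to\mathbf A^m_S$ be any quasi-finite $S$-morphism, and let $\mathcal O$ be the local ring of $\mathbf A^m_S$ at the image of $t$. We claim that
$$\operatorname{fd}_{\mathcal O}M_t=m-\delta(t).\tag{1}$$

By quasi-finiteness, the completion $\widehat M_t$ is a finite $\widehat{\mathcal O}$-module. By faithful flatness of completion, its projective dimension is $\operatorname{fd}_{\mathcal O}M_t$. Both $\widehat M_t$ and $\widehat{\mathcal O}$ are flat over $\mathcal O_{S,s}$, so a minimal free resolution remains one after tensoring with $\kappa(s)$. The ring $\widehat{\mathcal O}\otimes\kappa(s)$ is regular of dimension $m-\operatorname{trdeg}(\kappa(t)/\kappa(s))$. The Auslander–Buchsbaum formula now gives (1).

Apply (1) first to a closed immersion of $T$ in an affine space. Projective dimension is upper semicontinuous, so $W_d=\{t\mid\delta(t)\le d\}$ is closed. Its fibres have dimension $\le d$, since its points have transcendence degree $\le d$. Choose $y_1,\dots,y_n$ by 1.3.1. Wherever $y_d$ is invertible we have $\delta\ge d$, and (1) gives $(*)$.

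For the last assertion take $M=B$. Then $\delta=n$ everywhere, and (1) gives flatness. ∎

**1.3.3 Lemma.** *Let $A$ be any ring and $C=\Lambda\oplus F$ a standard algebra. There is a finite $\mathbf P^n_S$-scheme, flat and of finite presentation over $S$, whose restriction to $\mathbf A^n_S$ is $\operatorname{Spec}C$. If $F$ is free over $\Lambda$, it can be taken locally free over $\mathbf P^n_S$.*

*Given a $C$-module $F'$ which is standard over $\Lambda$, one can also arrange that $F'$ extends to an $S$-flat sheaf of finite presentation.*

*Proof.* Choose generators $x_1,\dots,x_m$ of $F$ adapted to a filtration with quotients $\Lambda_{d_1},\dots,\Lambda_{d_m}$. An $A$-basis of $C$ is formed by the monomials in $y_1,\dots,y_n$, together with the products of each $x_i$ by the monomials in $y_1,\dots,y_{d_i}$. Call these the basic monomials. In $C$ there are relations
$$y_lx_i=\sum_{j<i}\lambda_{lij}\,x_j\quad(l>d_i),\qquad x_ix_j=\sum_l\mu_{ijl}\,x_l,\tag{2}$$
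with coefficients in $\Lambda$. Let $c\ge1$ bound the degrees of these coefficients. Give each $y_l$ weight $1$, and give $x_i$ weight $c(m+i)$. In each relation, the monomial on the left then has strictly greater weight than every monomial on the right.

Homogenize (2) with a new variable $y_0$ of weight $1$. Let $\widetilde C$ be the quotient of the polynomial ring $A[y_0,y,x]$ by the resulting relations. A monomial in $y,x$ which is not basic is divisible by a left side of (2). By induction on the weight, $\widetilde C$ is therefore spanned by the products of the basic monomials with the powers of $y_0$. These products are linearly independent, as one sees in each degree by setting $y_0=1$.

Thus $\widetilde C$ is free over $A$ and finite over $A[y_0,\dots,y_n]$, and $\widetilde C/(y_0-1)=C$. The scheme $\operatorname{Proj}\widetilde C$ has the required properties. If $F$ is free, take for the $x_i$ a basis; then $\widetilde C$ is free over $A[y_0,\dots,y_n]$.

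For the last assertion, apply the construction to the standard algebra $C\oplus F'$ in which $F'$ has square zero. Choose generators separately in $F$ and in $F'$. The relations can be taken homogeneous for the auxiliary grading in which $C$ has degree $0$ and $F'$ has degree $1$. The homogenized algebra then splits as $\widetilde C\oplus\widetilde F'$, where $\widetilde C$ has the properties above and $\widetilde F'$ defines the required sheaf. ∎

## 2. Known cases

### 2.1. Over a Dedekind base

Embed the flat affine scheme $T$ in a projective space over $S$. Its schematic closure is torsion-free over $S$, hence flat.

### 2.2. After blowing up

Let $S$ be integral and noetherian, and let $X$ be any compactification of $T$. By [RG, I, 5.2.2], there is a blow-up $S'\to S$ for which the strict transform of $X$ is flat over $S'$. Since $T$ is already flat, this strict transform contains $T\times_SS'$.

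### 2.3. Locally, for étale and smooth morphisms

An étale algebra is locally a localization of $A[x]/(f)$ with $f$ monic. A smooth algebra is locally of this form over a polynomial ring, and one homogenizes $f$, giving $x$ a large weight.

For arbitrary flat algebras of finite presentation, the closest statement is that of [RG, I, §3.3]. They become projective modules after passing to étale neighbourhoods on both the source and the base.

## 3. Approximation by standard modules

### 3.1. A variant of Lazard's theorem

**3.1.1 Proposition.** *Let $A$ be noetherian and let $M$ be a $\Lambda$-module satisfying $(*)$. Every homomorphism $Q\to M$, with $Q$ a finite $\Lambda$-module, factors through a standard module.*

All Tor and Ext groups in this section are taken over $\Lambda$. We begin with a lemma.

**3.1.2 Lemma.** *Let $M$ satisfy $(*)$. If $N$ is a $\Lambda$-module with $\operatorname{Tor}_1(\Lambda_d,N)=0$ for all $d$, then $\operatorname{Tor}_1(M,N)=0$.*

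*Proof.* Put $N_d=N\otimes_\Lambda\Lambda_d$. The hypothesis gives exact sequences
$$0\to N_d\xrightarrow{\,y_d\,}N_d\to N_{d-1}\to0 .$$
We show by induction on $d$ that $\operatorname{Tor}_i(M,N_d)=0$ for $i>n-d$. For $d=0$, this follows from $\operatorname{fd}M\le n$.

Let $d\ge1$ and $i>n-d$. By induction $\operatorname{Tor}_{i+1}(M,N_{d-1})=0$, so $y_d$ acts injectively on $\operatorname{Tor}_i(M,N_d)$. By $(*)$, this module vanishes after inverting $y_d$. It is therefore zero. The case $d=n$ is the assertion. ∎

### 3.2. Proof of the proposition

**3.2.1.** We construct an exact sequence
$$0\to K\to P\to M\to0\tag{3}$$
such that $\operatorname{Ext}^1(\Lambda_d,K)=0$ for all $d$, and such that every finite subset of $P$ lies in a standard submodule.

Start with an exact sequence $0\to K_0\to P_0\to M\to 0$ in which $P_0$ is free. Given $K_j\subset P_j$, let $D_j$ be the direct sum of one copy of $\Lambda_d$ for each $d$ and each class in $\operatorname{Ext}^1(\Lambda_d,K_j)$. These classes define an extension
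$$0\to K_j\to K_{j+1}\to D_j\to0,$$
and each of them vanishes in $\operatorname{Ext}^1(\Lambda_d,K_{j+1})$. Let $P_{j+1}$ be the pushout of $P_j$ along $K_j\to K_{j+1}$. Then $P_{j+1}/K_{j+1}=M$ and $P_{j+1}/P_j=D_j$. Put $K=\bigcup K_j$ and $P=\bigcup P_j$. As $\Lambda$ is noetherian, $\operatorname{Ext}^1(\Lambda_d,-)$ commutes with this union, so $\operatorname{Ext}^1(\Lambda_d,K)=0$.

A finite subset of $P_0$ lies in a finite free submodule. Suppose the second property known for $P_j$, and take a finite subset of $P_{j+1}$. It lies in a finite submodule $Q'$ whose image in $D_j$ is a finite partial sum $D'$. The finite module $Q'\cap P_j$ lies in a standard submodule $F'\subset P_j$. Then $Q'+F'$ is an extension of $D'$ by $F'$, hence is standard.

**3.2.2.** Write $K^*=\operatorname{Hom}_{\mathbf Z}(K,\mathbf Q/\mathbf Z)$. We have
$$\operatorname{Tor}_1(\Lambda_d,K^*)=\operatorname{Ext}^1(\Lambda_d,K)^*=0 .$$
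By 3.1.2, it follows that $\operatorname{Ext}^1(M,K^{**})=\operatorname{Tor}_1(M,K^*)^*=0$.

Pull back (3) along $Q\to M$. The resulting class is therefore killed by the map
$$\operatorname{Ext}^1(Q,K)\to\operatorname{Ext}^1(Q,K^{**})=\operatorname{Ext}^1(Q,K)^{**}.$$
Here the equality is computed with a resolution of $Q$ by finite free modules, and the map is the injective biduality map. So the class is zero, and $Q\to M$ lifts to $P$. The image of the lift lies in a standard submodule. ∎

## 4. An algebra with small multiplication

### 4.1. Statement

**4.1.1 Proposition.** *Let $R\subset B$ be as in 1.1.3, and let $I\subset R$ be an admissible ideal. There is a non-unital $R$-algebra $\mathfrak b$, free of finite rank as a module, such that:*

*(a) $\mathfrak b\cdot\mathfrak b\subset I\mathfrak b$;*

*(b) the $B$-algebra $B\otimes_R\mathfrak b$ is isomorphic to a product $B\times\mathfrak b'$, with $\mathfrak b'$ non-unital.*

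If $I$ contains an element $a$ invertible in $B$, one may take $\mathfrak b=R\beta$ with $\beta^2=a\beta$. In general, we construct a proper $R$-scheme which has an isolated section over $B$. A linear form with coefficients in $I$, invertible along this section, will play the role of $a$.

### 4.2. A system of equations

**4.2.1.** Write $B=R[h_1,\dots,h_m]$ with $m\ge1$. By 1.1.3 there are elements $g_1,\dots,g_{r-1}\in R$, with $r\ge2$, which generate the unit ideal of $B$ and satisfy $g_ih_j\in R$ for all $i,j$. Let $g$ be the column $(g_1,\dots,g_{r-1},0)$.

Elementary operations over $B$ make the last entry of $g$ equal to $1$, and then the other entries equal to $0$. Hence there is an $r\times(r-1)$ matrix $\Gamma$ over $B$ such that the square matrix $(g\mid\Gamma)$ is invertible.

List the monomials in $h_1,\dots,h_m$ up to a sufficiently large positive degree, in order of increasing degree, as $w_0=1,w_1,\dots,w_p$. Introduce variables $v=(v_0,\dots,v_p)$. The following statements then hold.

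- For each $i\ge1$ we have $w_i=h_{j(i)}w_{i'}$ for some $j(i)$ and some $i'<i$.
- There is a matrix $\Gamma(v)$ of linear forms over $R$ with $\Gamma(w)=\Gamma$.
- There is a linear form $\ell(v)$ with coefficients in $I$ such that $\ell(w)=1$. This uses $IB=B$.

**4.2.2.** For $1\le i\le p$, let $u^{(i)}$ be a column of $r-1$ new variables, and put
$$E_i=g\,v_i-(h_{j(i)}g)\,v_{i'}+\Gamma(v)\,u^{(i)}.$$
The entries of $E_i$ are polynomials over $R$, linear and homogeneous in $v$.

Put $N=p(r-1)$ and $q=pr=p+N$. List the new variables as $u_1,\dots,u_N$, and list the entries of the columns $E_i$ as $\varepsilon_1,\dots,\varepsilon_q$. Define
$$f_l=\varepsilon_l+\sum_{\substack{i+j=l\\ 0\le i\le p,\ 1\le j\le N}}v_i\,u_j^2\qquad(1\le l\le q).$$
These are sections of $\mathcal O(1)$ on $X=\mathbf P^p_R\times_R\mathbf A^N_R$. Let $Z\subset X$ be their zero scheme.

**4.2.3 Lemma.** *(i) The image of $Z$ in $\mathbf A^N_R$ is closed, and is finite over $R$.*

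*(ii) The point $(v,u)=(w,0)$ defines a section $\sigma$ of $Z_B\to\operatorname{Spec}B$ whose image is open and closed. The $f_l$ form a regular sequence at each point of $\sigma$.*

*Proof.* (i) Homogenize the $f_l$ to degree $2$ in the variables $u$. On the hyperplane at infinity of $\mathbf P^N$, the equations say that
$$\Bigl(\sum_{i=0}^p v_i\tau^i\Bigr)\Bigl(\sum_{j=1}^N u_j^2\tau^j\Bigr)=0$$
as a polynomial in $\tau$. Over a field, this forces $v=0$ or $u=0$. Hence $Z$ is closed in $\mathbf P^p_R\times_R\mathbf P^N_R$, and so is proper over $R$. Its image in $\mathbf A^N_R$ is proper and affine over $R$, hence finite.

(ii) The $f_l$ vanish at $(w,0)$, since $w_i=h_{j(i)}w_{i'}$. Work in the chart $v_0=1$, which has $p+N=q$ coordinates. The terms $v_iu_j^2$ do not contribute to the Jacobian matrix at $(w,0)$. At this point,
$$dE_i=g\,dv_i+\Gamma\,du^{(i)}-(h_{j(i)}g)\,dv_{i'} .$$
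Since $i'<i$, the Jacobian matrix is block triangular, and all its diagonal blocks equal $(g\mid\Gamma)$. It is therefore invertible.

So $(f_1,\dots,f_q)$ defines a morphism to $\mathbf A^q_B$ which is étale along $\sigma$. In particular the sequence is regular there, and $Z_B$ is étale over $B$ along $\sigma$. The section is therefore open. It is closed because $Z_B$ is separated. ∎

### 4.3. Proof of Proposition 4.1.1

The scheme $Z$ need not be finite or flat over $R$, so we use its Koszul complex in place of its structure sheaf. Let $\mathcal K$ be the Koszul complex of $(f_1,\dots,f_q)$ on $X$, with terms
$$\mathcal K^{-j}=\textstyle\bigwedge^j\bigl(\mathcal O(-1)^{q}\bigr),\qquad 0\le j\le q .$$
It is a sheaf of graded-commutative differential graded algebras, and it is exact outside $Z$. The cup product in hypercohomology makes
$$G=\bigoplus_{d\in\mathbf Z}G_d,\qquad G_d=\mathbb H^0\bigl(X,\mathcal K(d)\bigr),$$
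a commutative graded algebra over $R[v_0,\dots,v_p]$. Put $\mathfrak b=G_{-1}$, with the product
$$\beta*\beta'=\ell\,\beta\beta' .$$
This product is commutative and associative. Write $\ell=\sum c_iv_i$ with $c_i\in I$. Then $\beta*\beta'=\sum c_i\,(v_i\beta\beta')$, and each $v_i\beta\beta'$ lies in $G_{-1}$. This proves (a).

*The module $\mathfrak b$ is finite projective.* On $\mathbf P^p$, the sheaf $\mathcal O(-j-1)$ has no cohomology for $0\le j<p$. For $j\ge p$ it has cohomology only in degree $p$. The hypercohomology of $\mathcal K(-1)$ is therefore the homology of the complex $L$ with terms
$$L_i=H^p\bigl(X,\mathcal K^{-p-i}(-1)\bigr),\qquad 0\le i\le q-p=N,$$
and $\mathfrak b=H_0(L)$.

The $L_i$ are finite free $R[u_1,\dots,u_N]$-modules, and this description commutes with base change. By 4.2.3 (i), the homology of $L$ is supported on a closed subscheme finite over $R$. Likewise, the homology of each $L\otimes_R\kappa$ has finite length. Thus $\mathfrak b$ is finite over $R$, and it is flat by 1.2.3.

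*Proof of (b).* Write $Z_B=\sigma\sqcup Z'$. The open sets $X_B\smallsetminus Z'$ and $X_B\smallsetminus\sigma$ cover $X_B$, and $\mathcal K$ is exact on their intersection. By flat base change and Mayer–Vietoris, restriction to these two open sets gives a decomposition of graded algebras
$$B\otimes_RG=G^\sigma\times G'.$$
On the first open set, $\mathcal K$ resolves $\mathcal O_\sigma$, by 4.2.3 (ii). Hence $G^\sigma=B[v_0,v_0^{-1}]$. In this ring $v_i=w_iv_0$, so $\ell=\ell(w)v_0=v_0$. Consequently
$$B\otimes_R\mathfrak b=Bv_0^{-1}\times G'_{-1},\qquad v_0^{-1}*v_0^{-1}=v_0^{-1},$$
which is (b).

Finally, choose a finite projective module whose direct sum with $\mathfrak b$ is free, and give it the zero multiplication. The product algebra is free and still satisfies (a) and (b). ∎

## 5. Existence of the compactification

### 5.1. Statement

**5.1.1 Theorem.** *Let $A$ be a ring, and $B$ a flat $A$-algebra of finite presentation with fibres of dimension $\le n$. Put $T=\operatorname{Spec}B$.*

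*(i) There are open immersions of $S$-schemes*
$$T\hookrightarrow\operatorname{Spec}C\hookrightarrow\overline T,$$
*where $C$ is a standard $A[y_1,\dots,y_n]$-algebra, and $\overline T$ is finite over $\mathbf P^n_S$ and flat of finite presentation over $S$.*

*(ii) If the fibres of $T$ are Cohen–Macaulay of pure dimension $n$, one can take $C$ free over $A[y_1,\dots,y_n]$, and $\overline T$ finite locally free over $\mathbf P^n_S$.*

*(iii) Given an $A$-flat $B$-module $M$ of finite presentation, one can also arrange that $M$ extends to an $S$-flat sheaf of finite presentation on $\overline T$.*

### 5.2. Proof

We prove the three assertions together. Take $M=0$ if no module is given.

**5.2.1. Reduction to a noetherian base.** By [EGA IV, 8.9.1 and 11.2.6], $B$ and $M$ come from flat objects over a finitely generated subring of $A$. On such a model, the locus where the fibre has dimension $>n$ is closed. So is the locus $\{\delta<n\}$ attached to the structure sheaf in the proof of 1.3.2.

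Both loci commute with base change; for the second, apply formula (1) to a closed immersion of a fibre. If one of them becomes empty over $A$, it does so over a finitely generated subring. Thus the hypotheses on the fibres descend. The conclusions are stable under base change, so we may assume $A$ noetherian.

**5.2.2. The modules.** Apply 1.3.2 to $B\oplus M$. This makes $B$ a quasi-finite $\Lambda$-algebra for which both $B$ and $M$ satisfy $(*)$. Choose a finite $\Lambda$-subalgebra $R\subset B$ as in 1.2.1, and a finite $R$-submodule $M_0\subset M$ which generates $M$ over $B$.

By 3.1.1, the two inclusions factor $\Lambda$-linearly through standard modules:
$$R\xrightarrow{\ \iota\ }F\xrightarrow{\ \varphi\ }B,\qquad M_0\xrightarrow{\ \iota'\ }F'\xrightarrow{\ \varphi'\ }M .$$
In case (ii), $B$ is flat over $\Lambda$ by 1.3.2, and we take $F$ free by 1.2.2. By 1.1.3 there is an admissible ideal $I\subset R$ such that
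$$I\,\varphi(F)\,\varphi(F)\subset R,\qquad I\,\varphi(F)\,\varphi'(F')\subset M_0 .\tag{4}$$

**5.2.3. The algebra.** Let $\mathfrak b$ be given by 4.1.1 for this ideal, and choose a basis $\mathfrak b=R^k$. Applying $\iota$ and $\varphi$ to each coordinate gives $\Lambda$-linear maps
$$\mathfrak b\xrightarrow{\ \iota\ }F^k\xrightarrow{\ \Phi\ }B\otimes_R\mathfrak b ,$$
whose composite is the inclusion.

The structure constants of $\mathfrak b$ lie in $I$. By (4), the product of two elements of $\Phi(F^k)$ therefore lies in $\mathfrak b$. For $x,x'\in F^k$ we may thus define
$$x*x'=\iota\bigl(\Phi(x)\Phi(x')\bigr).$$
This product is $\Lambda$-bilinear and commutative, and $\Phi(x*x')=\Phi(x)\Phi(x')$. It is associative, since
$$(x*x')*x''=\iota\bigl(\Phi(x)\Phi(x')\Phi(x'')\bigr)=x*(x'*x'').$$
Adjoining a unit gives a standard algebra $C=\Lambda\oplus F^k$.

Let $\chi:B\otimes_R\mathfrak b\to B$ be the projection given by 4.1.1 (b), and let $e$ be the unit of the factor $B$. Thus $\chi(e)=1$, and $\beta e=\chi(\beta)e$ for all $\beta\in B\otimes_R\mathfrak b$. Define a homomorphism of $\Lambda$-algebras
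$$\psi:C\to B,\qquad \psi(\lambda,x)=\lambda+\chi\Phi(x).$$

**5.2.4. The open immersion.** By 1.1.3 there is an admissible ideal $J\subset R$ with $Je\subset\mathfrak b$. Intersect it with an ideal defining the complement of $T$ in $\operatorname{Spec}R$. We may then also assume that $R_a=B_a$ for all $a\in J$.

For $a\in J$, put $\tilde a=\iota(ae)\in C$. Then $\psi(\tilde a)=a$. For $c=(\lambda,x)\in C$ we have
$$c\,\tilde a=\iota(\lambda ae)+\iota\bigl(\Phi(x)\,ae\bigr)=\iota\bigl(\psi(c)\,ae\bigr).$$
Hence $\tilde a$ annihilates $\ker\psi$, and $C_{\tilde a}\to B_a$ is injective. It is also surjective, because $\psi(C)\supset J\supset aR$ and $B_a=R_a$.

The open sets $D(a)$, for $a\in J$, cover $T$. Each of them is the inverse image of $D(\tilde a)\subset\operatorname{Spec}C$, and maps isomorphically onto it. So $T\to\operatorname{Spec}C$ is an open immersion. Lemma 1.3.3 now gives (i) and (ii).

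**5.2.5. The sheaf.** In the same way we have maps
$$M_0\otimes_R\mathfrak b\xrightarrow{\ \iota'\ }F'^k\xrightarrow{\ \Phi'\ }M\otimes_R\mathfrak b .$$
By (4), the rule $x\cdot z=\iota'(\Phi(x)\Phi'(z))$ is defined for $x\in F^k$ and $z\in F'^k$. As above, it makes $F'^k$ a $C$-module.

Let $\psi':F'^k\to M$ be the composite of $\Phi'$ with the projection induced by $\chi$. This map is $C$-linear. For $a\in J$, the element $ae\,\Phi'(z)$ depends only on $\psi'(z)$, so $\tilde a$ annihilates $\ker\psi'$. Moreover $\psi'\iota'(m\otimes ae)=am$ for $m\in M_0$. Hence $(F'^k)_{\tilde a}\to M_a$ is bijective.

Thus $F'^k$ restricts to $M$ on $T$, and the last assertion of 1.3.3 gives (iii). ∎

## 6. Consequences

### 6.1. Zariski's Main Theorem

The case $n=0$ of 5.1.1 (ii) reads as follows.

**6.1.1 Corollary.** *Let $B$ be a quasi-finite flat $A$-algebra of finite presentation. There is an $A$-algebra $C$, free of finite rank, together with an open $S$-immersion $\operatorname{Spec}B\to\operatorname{Spec}C$.*

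In particular, a finite locally free scheme over an affine open subscheme $V\subset S$ is open and closed in the restriction to $V$ of a finite free $S$-scheme.

### 6.2. Equations for flat morphisms

Fix a monomial order on a polynomial ring over $A$ in finitely many variables. A finite set of polynomials is a *monic Gröbner basis* if their leading coefficients equal $1$, and the monomials divisible by none of their leading monomials form an $A$-basis of the quotient.

**6.2.1 Corollary.** *For an $A$-algebra $B$, the following conditions are equivalent.*

*(i) $B$ is flat and of finite presentation.*

*(ii) $\operatorname{Spec}B$ is open in the spectrum of an $A$-algebra defined by a finite monic Gröbner basis.*

*(iii) $\operatorname{Spec}B$ is open in the pullback to $S$ of the universal family over the Hilbert scheme of some $\mathbf P^m_{\mathbf Z}$.*

*Proof.* Each of (ii) and (iii) implies (i). Conversely, assume (i), and apply 5.1.1. The relations (2) form a monic Gröbner basis for $C$, for any monomial order refining the weight. This gives (ii). The scheme $\overline T$ is finite over $\mathbf P^n_S$ and $S$ is affine, so $\overline T$ is a closed subscheme of some $\mathbf P^m_S$. It is flat and of finite presentation, which gives (iii). ∎

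Consequently every flat morphism of schemes, locally of finite presentation, has the forms (ii) and (iii) locally for the Zariski topology. Condition (iii) also shows that an affine flat family of finite presentation, whatever its singularities, is an open part of a projective flat family over the same base.

### 6.3. Separated étale schemes

We use the following theorem of Zelich [Ze, 4.1]. *Let $X\to Y$ be a morphism of finite type between locally noetherian schemes, with $X$ normal and $Y$ excellent and regular. Then the inclusion into $X$ of the largest open subscheme étale over $Y$ is an affine morphism.*

**6.3.1 Corollary.** *Let $S$ be affine, excellent and regular. The quasi-compact separated étale $S$-schemes are exactly the open subschemes of the étale loci of the finite free $S$-schemes. In particular, for every flat $S$-scheme $T$ of finite presentation, the scheme $\pi^s(T/S)$ of* [Fe] *is open in a finite free $S$-scheme.*

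*Proof.* Let $E$ be quasi-compact, separated and étale over $S$. The normalization $X$ of $S$ in $E$ is normal and finite over $S$, and it contains $E$ as an open subscheme. Its étale locus contains $E$, and is affine by Zelich's theorem. Apply 6.1.1 to this locus. The converse is clear. ∎

## 7. Examples

Let $k$ be a field of characteristic different from $2$. Let $A\subset k[u,v]$ be the ring of invariants of $(u,v)\mapsto(-u,-v)$, so that $S$ is a quadric cone. Let $S^\circ$ be the complement of its vertex. We use twice the following fact: a proper flat $S$-scheme with finite generic fibre is finite, because its fibre dimension is constant.

### 7.1. The source cannot be arbitrary

The scheme $T=\mathbf A^2\smallsetminus\{0\}$ is quasi-affine and étale over $S$. *It has no flat compactification.*

Suppose that $\overline T$ is one. Since $T$ is finite over $S^\circ$, it is open and closed in $\overline T\times_SS^\circ$. The sheaf $\mathcal O_S$ is the direct image of its restriction to $S^\circ$. By flat base change, the same holds for $\mathcal O_{\overline T}$ and $\overline T\times_SS^\circ$. So the idempotent defining $T$ extends to $\overline T$, and we may assume that $\overline T\times_SS^\circ=T$.

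Then $\overline T$ is finite over $S$, and its ring is $\Gamma(T,\mathcal O_T)=k[u,v]$. This ring is not flat over $A$: its generic rank is $2$, while its fibre at the vertex has length $3$.

In particular, regularity cannot be weakened to normality in 6.3.1.

### 7.2. New components are needed

Put $a=u-v^2$ and $b=u+v^2$, so that $t=ab$ lies in $A$. The algebra $B=k[u,v][1/t]$ is étale over $A$. By 6.1.1, $T=\operatorname{Spec}B$ has a flat compactification. *It is dense in none of them.*

Suppose that $T$ is dense in a flat compactification $\overline T$. Since $T$ is finite over $\operatorname{Spec}A_t$, it is the whole inverse image of this open set in $\overline T$. Hence $\overline T$ is finite locally free of rank $2$. The trace splits its ring as $A\oplus L$, with $L$ invertible.

As $A$ is a normal graded domain with $A_0=k$, we have $\operatorname{Pic}A=0$. So $L$ has a generator. Its image in $B$ is anti-invariant, and it is a unit because $B$ is étale over $A_t$.

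Now the units of $B$ are the elements $c\,a^ib^j$, with $c\in k^\times$ and $i,j\in\mathbf Z$. The involution sends such an element to $(-1)^{i+j}c\,a^jb^i$. An anti-invariant unit would thus have $i=j$, and would then be invariant. This is a contradiction.
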